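\documentclass[12pt,a4paper]{article}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem*{question*}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\proj}{proj}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\vol}{vol}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\ZZ}{\mathbf{Z}}

\title{Simple lattices of large systole in products of trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $T_1$ and $T_2$ be regular trees of degrees $d_1,d_2\geq 6$ and let $G=U(\Alt(d_1))^+\times U(\Alt(d_2))^+$. We construct virtually simple cocompact lattices in $G$, with dense projections, whose covolume tends to infinity and whose systole is of the order of the logarithm of the covolume, as for congruence subgroups of arithmetic groups. In particular, a fixed product of two trees carries simple lattices of arbitrarily large systole. The lattices are obtained by re-gluing twenty hyperplanes in a product of two finite graphs. No computer is used. The same construction gives irreducibly confined discrete subgroups of infinite covolume in $G$, which do not exist in higher rank semisimple Lie groups.
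\end{abstract}

\section{Introduction}

Let $T_1$ and $T_2$ be locally finite regular trees, and let $\Gamma\leq\Aut(T_1)\times\Aut(T_2)$ act freely on $T_1\times T_2$. The \textbf{systole} $\sys(\Gamma)$ is the least distance, in the $1$-skeleton, by which a non-trivial element of $\Gamma$ moves a vertex. We write $\vol(\Gamma)$ for the number of orbits of vertices, which is proportional to the covolume. This text is about the following question.

\begin{question*}
Can a fixed product of two trees carry simple cocompact lattices of arbitrarily large systole?
\end{question*}

For an arithmetic lattice, a large systole is obtained by passing to congruence subgroups. The systole then grows like the logarithm of the covolume, as first shown for surfaces by Buser and Sarnak \cite{BuserSarnak}. The quotients converge to their universal cover in the sense of Benjamini and Schramm, and this is the source of much of their asymptotic geometry, see \cite{ABB}. A simple lattice has no proper subgroup of finite index, so every step in such a sequence has to be built anew.

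The first simple lattices in products of trees are due to Burger and Mozes \cite{BM2}. Smaller ones were found by Rattaggi \cite{Rattaggi} and Radu \cite{Radu}. Lazarovich, Levcovitz and Margolis \cite{LLM} showed that they become very numerous when the degrees grow, and Amir and Lazarovich \cite{AL} replaced one of the trees by a Davis complex. The examples in products of trees come from groups acting simply transitively on the vertices. There are only finitely many such groups for given degrees, so they give bounded systole. More generally, Caprace and Le Boudec \cite{CLB} proved finiteness theorems for lattices with dense projections and a bounded number of orbits. We are not aware of any earlier sequence of simple lattices in a fixed product of trees with unbounded systole.

From now on $T_t$ has degree $d_t\geq 6$. We write $G_t=U(\Alt(d_t))^+\leq\Aut(T_t)$ for the simple Burger--Mozes group recalled in \S\ref{section:groups}, and $G=G_1\times G_2$.

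\begin{maintheorem}\label{main:log}
There exist $c>0$ and a sequence of torsion-free, virtually simple, cocompact lattices $\Gamma_m\leq G$, with dense projections on $G_1$ and $G_2$, such that
$$\vol(\Gamma_m)\to\infty\qquad\text{and}\qquad\sys(\Gamma_m)\geq c\log\vol(\Gamma_m).$$
\end{maintheorem}

This rate is optimal. Indeed, balls of radius less than $\sys(\Gamma)/2$ embed in the quotient, so $\sys(\Gamma)\leq 2\log_2\vol(\Gamma)+2$ for every $\Gamma$. Theorem~\ref{main:log} answers the question above.

\begin{maincorollary}\label{main:simple}
For each $R$, the group $G$ contains a torsion-free simple cocompact lattice with dense projections and systole at least $R$. In particular $G$ contains infinitely many pairwise non-isomorphic simple lattices, and $T_1\times T_2$ is a Benjamini--Schramm limit of finite square complexes with simple fundamental group.
\end{maincorollary}

Both statements come from a surgery on products of graphs. In \S\ref{section:groups} we describe a vertex-transitive discrete group $\hat L_t\leq\Aut(T_t)$ and a free normal subgroup $\pi_t$ of finite index in it. Call a graph $Y_t=N_t\backslash T_t$ \textbf{admissible} if $N_t$ is a non-trivial normal subgroup of $\hat L_t$ contained in $\pi_t$ and if $Y_t$ has girth at least $100$.

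\begin{maintheorem}\label{main:surgery}
Let $Y_1$ and $Y_2$ be finite admissible graphs of girth at least $g$. One can modify $Y_1\times Y_2$, changing only the cells that lie over ten edges of $Y_1$ or over ten edges of $Y_2$, so as to obtain a square complex $X$ with the following properties. Its universal cover is $T_1\times T_2$, and $\pi_1(X)$ is a virtually simple cocompact lattice in $G$ with dense projections and systole at least $\lfloor g/100\rfloor$.
\end{maintheorem}

Thus changing an arbitrarily small proportion of the squares can turn a direct product of free groups into a virtually simple group, without creating any short loop.

The surgery also applies to infinite graphs. Following Bader, Gelander and Levit \cite{BGL}, a subgroup $\Lambda$ of a locally compact group is \textbf{irreducibly confined} if it meets each proper normal subgroup trivially and if no Chabauty limit of conjugates of $\Lambda$ is contained in a proper normal subgroup. Extending work of Fr\k{a}czyk and Gelander \cite{FG}, they proved that a discrete irreducibly confined subgroup of a connected center-free semisimple Lie group of rank at least two is a lattice. This fails for products of trees.

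\begin{maintheorem}\label{main:confined}
The group $G$ contains a torsion-free discrete subgroup of infinite covolume which is irreducibly confined and has dense projections.
\end{maintheorem}

Our strategy for simplicity is that of Burger and Mozes, namely to combine their Normal Subgroup Theorem with a failure of residual finiteness. The mechanism for that failure goes back to them and to Wise \cite{Wise}. The compatibility condition in Definition~\ref{definition:datum} resembles the one in Scott's mock reflection groups \cite{Scott}, and the cyclic pattern in which we use it is that of Higman's group \cite{Higman}. The computation in \S\ref{subsection:linear} is of the kind used for lamplighter automata, see \cite{BDR,CV}. The new ingredient is a way to twist a product so that the active hyperplanes are far apart from each other and still produce dense projections.

We do not bound the index of the simple subgroup in $\Gamma_m$, so the logarithmic estimate is proved for the virtually simple groups only. We do not treat degrees less than $6$. The existence of simple lattices in products of three trees, which motivates the last section of \cite{Radu}, remains open (see \S\ref{section:remarks}).

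\section{The group $U(\Alt(d))$ and one of its lattices}\label{section:groups}

Let $T$ be the $d$-regular tree, with $d\geq 6$. Its vertices have \textbf{type} $0$ or $1$ according to the bipartition. A \textbf{legal coloring} is a map $i\colon V(T)\to\{1,\dots,d\}$ that is bijective on the neighbors of each vertex. Given $i$, an automorphism $h$ of $T$ induces a permutation of $\{1,\dots,d\}$ at each vertex $x$, by comparing the colors of the neighbors of $x$ and of $hx$. This is its \textbf{local action} at $x$. The group $U(\Alt(d))$ consists of the automorphisms whose local actions are all even, and $U(\Alt(d))^+$ is its type-preserving subgroup of index $2$. Up to conjugation, these groups do not depend on $i$.

We use two results from the literature.

\begin{theorem}[Tits, Burger--Mozes]\label{theorem:BM}
\quad
\begin{enumerate}[(i)]
\item The group $U(\Alt(d))^+$ is simple, non-discrete and $2$-transitive on $\partial T$.
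\item Let $J\leq U(\Alt(d))$ be closed, non-discrete and vertex-transitive. If a vertex stabilizer of $J$ acts as $\Alt(d)$ on the neighbors of that vertex, then $J=U(\Alt(d))$.
\end{enumerate}
\end{theorem}

\begin{proof}
See \cite{Tits} and \cite[\S3.2]{BM1} for (i), and \cite[Proposition~3.3.1]{BM1} for (ii).
\end{proof}

\begin{theorem}[Normal Subgroup Theorem]\label{theorem:NST}
Let $\Gamma\leq\Aut(T_1)\times\Aut(T_2)$ be a cocompact lattice such that $\overline{\proj_t(\Gamma)}$ is $2$-transitive on $\partial T_t$ for $t=1,2$. Then $\Gamma$ is residually finite or virtually simple.
\end{theorem}

\begin{proof}
This is due to Burger--Mozes \cite[Theorem~4.1]{BM2} and Bader--Shalom \cite{BaderShalom}. See \cite[\S5.1]{Radu} for this formulation.
\end{proof}

The type and the color of a vertex define a covering map from $T$ to the complete bipartite graph $K_{d,d}$. Let $\pi$ be its deck group. A pair $(\alpha,\beta)\in\Alt(d)\times\Alt(d)$ acts on $K_{d,d}$, with $\alpha$ permuting the vertices of type $0$ and $\beta$ those of type $1$. Let $L\leq\Aut(T)$ be the group of all lifts of these automorphisms. It is transitive on unoriented edges. The stabilizer $L(x)$ of a vertex maps isomorphically onto the stabilizer of its image in $K_{d,d}$, and we write its elements as pairs $(\alpha,\beta)$. The stabilizer of an edge acts on the remaining edges at its two endpoints as $\Alt(d-1)\times\Alt(d-1)$.

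Fix adjacent vertices $v$ and $v^*$, of types $0$ and $1$, both of color $d$. Let $\iota$ be the color-preserving involution of $T$ that exchanges them, and set $\hat L=L\rtimes\langle\iota\rangle$. For a subset of $T$ or an element of $L$, a star denotes the image or the conjugate under $\iota$. Note that $(\alpha,\beta)^*=(\beta,\alpha)$.

Let $r$ be the ray that starts at $v$ and whose vertices have the colors $d,1,3,2,d,1,3,2,\dots$ It does not contain $v^*$. Set
$$H=\{(\alpha,\beta)\in L(v)\mid \alpha\text{ fixes $3$ and $d$, and }\beta\text{ fixes $1$ and $2$}\}\cong\Alt(d-2)^2,$$
and let $a=\big((1\,2)(4\,5),1\big)\in H$.

\begin{lemma}\label{lemma:L}
\quad
\begin{enumerate}[(i)]
\item The group $H$ fixes $r$ pointwise, and $H^*$ fixes $r^*$ pointwise.
\item We have $L=\langle H,H^*\rangle$.
\item The elements $a$ and $a^*$ are commuting involutions fixing $v$ and $v^*$. The first edge of $r$ is moved by $a^*$, and the first edge of $r^*$ is moved by $a$.
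\end{enumerate}
\end{lemma}

\begin{proof}
The group $H$ fixes $v$ and all colors met along $r$, which gives (i). Point (iii) is read off from $a^*=\big(1,(1\,2)(4\,5)\big)$.

For (ii), let $B=L(v)\cap L(v^*)=\Alt(d-1)^2$. Put $S=\{1,2,4,5,\dots,d-1\}$ and $S'=\{3,4,\dots,d-1\}$. Then
$$H\cap B=\Alt(S)\times\Alt(S')\qquad\text{and}\qquad H^*\cap B=\Alt(S')\times\Alt(S).$$
The sets $S$ and $S'$ meet, have at least three elements each, and cover $\{1,\dots,d-1\}$. So these two groups generate $B$. Now $B$ is a maximal subgroup of $L(v)$, and $H\not\leq B$. Hence $\langle H,H^*\rangle$ contains $L(v)$, and similarly it contains $L(v^*)$. These two stabilizers generate $L$, because $L$ is type-preserving and edge-transitive.
\end{proof}

We finally recall the usual source of graphs of logarithmic girth.

\begin{lemma}\label{lemma:girth}
There are constants $c_0,n>0$ and, for each large integer $m$, a normal subgroup $N_m$ of $\hat L$ contained in $\pi$, such that $N_m\backslash T$ has girth at least $c_0\log m$ and has at most $2d\,m^{n^2}$ vertices.
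\end{lemma}

\begin{proof}
The group $\hat L$ is finitely generated and virtually free, so it embeds in some $\mathrm{GL}_n(\ZZ)$. Let $N_m$ consist of the elements of $\pi$ that are trivial modulo $m$. Then $[\pi:N_m]\leq m^{n^2}$. A non-trivial element of $N_m$ has an entry of absolute value at least $m-1$, so its word length is at least a constant times $\log m$. An element of translation length $\ell\geq 1$ is conjugate in $\hat L$ to one that moves $v$ by $\ell$, and the latter has word length $O(\ell)$. As $N_m$ is normal, the bound on the girth follows.
\end{proof}

\section{Twisted products of graphs}\label{section:twisted}

In this section $Y_t$ is a connected bipartite $d_t$-regular graph, finite or not. We write $E(Y_t)$ for its set of oriented edges. An edge $e$ has an origin $o(e)$, a terminus $t(e)$ and an inverse $\bar e$. The group of type-preserving automorphisms is denoted by $\Aut(Y_t)^+$.

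\subsection{Twisting data and square complexes}

\begin{definition}\label{definition:datum}
A \textbf{twisting datum} consists of two maps
$$\tau\colon E(Y_1)\to\Aut(Y_2)^+\qquad\text{and}\qquad\sigma\colon E(Y_2)\to\Aut(Y_1)^+,$$
satisfying $\tau_{\bar e}=\tau_e^{-1}$ and $\sigma_{\bar f}=\sigma_f^{-1}$, such that for all $e\in E(Y_1)$ and $f\in E(Y_2)$ we have
\begin{equation}\tag{$*$}
\sigma_f e=e\qquad\text{or}\qquad\tau_e f=f.
\end{equation}
We call $\tau_e$ and $\sigma_f$ the \textbf{labels} of $e$ and $f$. An edge is \textbf{active} if its label is non-trivial. We also require that the graph $Y_t^\circ$ obtained by deleting the active edges be connected.
\end{definition}

\begin{lemma}\label{lemma:identities}
For all $e$ and $f$ we have $\sigma_{\tau_ef}\,e=\sigma_fe$ and $\tau_{\sigma_fe}\,f=\tau_ef$.
\end{lemma}

\begin{proof}
The first identity is clear if $\tau_ef=f$. Otherwise $\tau_e$ moves both $f$ and $\tau_ef$, so by $(*)$ both $\sigma_f$ and $\sigma_{\tau_ef}$ fix $e$. The second identity is symmetric.
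\end{proof}

We associate a square complex $X$ to a twisting datum. Its vertex set is $V(Y_1)\times V(Y_2)$. It has the following edges.
\begin{itemize}
\item For $e\in E(Y_1)$ and $y\in V(Y_2)$, a \emph{horizontal} edge \emph{over} $e$ goes from $(o(e),y)$ to $(t(e),\tau_ey)$. Its inverse is the edge over $\bar e$ that starts at $(t(e),\tau_ey)$.
\item For $f\in E(Y_2)$ and $x\in V(Y_1)$, a \emph{vertical} edge \emph{over} $f$ goes from $(x,o(f))$ to $(\sigma_fx,t(f))$. Its inverse is defined in the same way.
\end{itemize}
Given $e$ and $f$, put $e'=\sigma_fe$ and $f'=\tau_ef$. Start at $(o(e),o(f))$ and follow the edges over $e$ and then $f'$, or the edges over $f$ and then $e'$. By Lemma~\ref{lemma:identities}, both paths end at $(t(e'),t(f'))$. We glue a square to these two paths.

The same lemma shows that the pair $(\bar e,f')$ has opposite sides $\overline{e'}$ and $f$, and that the pair $(e',\bar f)$ has opposite sides $e$ and $\overline{f'}$. So all four corners of a square prescribe that same square, which we glue only once. The four corners lie at distinct vertices, as one sees from the types. Hence a horizontal edge and a vertical edge with a common origin span exactly one square. In other words, all links are complete bipartite.

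The complex $X$ contains the ordinary product $Y_1^\circ\times Y_2^\circ$, so it is connected. Its universal cover is therefore $T_1\times T_2$ (see \cite{Wise}). The group $\Gamma=\pi_1(X)$ is a discrete subgroup of $\Aut(T_1)\times\Aut(T_2)$. It acts freely on $T_1\times T_2$, so it is torsion-free.

A horizontal path $u$ is determined by its origin and by its projection $e_1\cdots e_n$ to $Y_1$. It moves the second coordinate by $\tau(u)=\tau_{e_n}\cdots\tau_{e_1}$. We define $\sigma(w)$ in the same way for a vertical path $w$.

If $u$ and $w$ have the same origin, then they span a unique rectangle of squares. We write $u*w$ for the side opposite to $w$, and call it the \textbf{transport} of $w$ along $u$. If $w$ is a single edge over $f$, then $u*w$ lies over $\tau(u)f$. If $u$ is a loop, then the corresponding element of $\Gamma$ fixes a vertex of $T_2$, and the map $w\mapsto u*w$ describes the action of its inverse on the paths of $T_2$ issuing from that vertex. The same holds with the two directions exchanged.

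\subsection{The systole of a twisted product}

\begin{proposition}\label{proposition:systole}
Suppose that for $t=1,2$ the graph $Y_t$ has girth at least $2\rho$, and that any two distinct unoriented active edges of $Y_t$ are at distance at least $\rho$. Then $\sys(\Gamma)\geq\rho$.
\end{proposition}

\begin{proof}
Suppose not. Then $X$ contains a closed path $uw$, where $u$ is horizontal and $w$ is vertical, both are reduced of length less than $\rho$, and they are not both trivial. Their projections to $Y_1$ and $Y_2$ are geodesics, and each of them contains at most one active edge.

Let $(x,y)$ be the origin of $u$, and let $x'$ be the end of its projection. The projection of $w$ goes from $\tau(u)y$ to $y$, and $\sigma(w)x'=x$.

If $u$ has no active edge, then the projection of $w$ is a closed geodesic. So $w$ is trivial, whence $x'=x$ and $u$ is trivial as well. The case where $w$ has no active edge is similar.

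So $u$ crosses an active edge $e$ and $w$ crosses an active edge $f$, and we have $\tau(u)=\tau_e$ and $\sigma(w)=\sigma_f$. Suppose that $\sigma_fe=e$. The vertex $x$ is closer to $o(e)$ than to $t(e)$, whereas $x'$ is closer to $t(e)$ than to $o(e)$. This is impossible, since $\sigma_f$ fixes $o(e)$ and $t(e)$ and sends $x'$ to $x$. If $\tau_ef=f$, the same argument applies to $y$ and $\tau_ey$. By $(*)$ there is no other case.
\end{proof}

\section{A twisting datum with twenty active edges}\label{section:datum}

\subsection{Marked edges in an admissible graph}

We return to the notation of \S\ref{section:groups}. Let $Y=N\backslash T$ be admissible, finite or not. Let $g$ be its girth and $\rho=\lfloor g/100\rfloor$. The types and colors descend to $Y$, and $\hat L$ acts on $Y$.

For $0\leq k\leq 4$, let $e_k$ be the edge of $r$ whose origin is at distance $2(k+1)\rho$ from $v$, oriented away from $v$. Let $W=\langle a,a^*\rangle\cong(\ZZ/2)^2$. By Lemma~\ref{lemma:L}, the $W$-orbits of $e_k$ and $e_k^*$ are $\{e_k,a^*e_k\}$ and $\{e_k^*,ae_k^*\}$. Let $D$ be the union of these orbits for $0\leq k\leq 4$, viewed as a set of twenty unoriented edges.

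These edges lie on the rays $r$, $a^*r$, $r^*$ and $ar^*$. Their mutual distances are at least $\rho$, and their convex hull has diameter at most $20\rho+3\leq g/4$. The hull therefore embeds isometrically in $Y$, and we keep the same names for the images.

\begin{lemma}\label{lemma:connected}
The graph $Y-D$ is connected, and all its vertices have degree at least $d-1$.
\end{lemma}

\begin{proof}
The edges of $D$ are pairwise disjoint, which gives the second claim. For the first one, it suffices to find for each $e\in D$ a cycle through $e$ that contains no other edge of $D$.

By edge-transitivity, $e$ lies on a cycle $Z$ of length $g$. At each endpoint of $e$, the hull of $D$ contains at most one edge other than $e$. The stabilizer of $e$ in $L$ permutes the other edges at the two endpoints transitively and independently. So we may assume that the two edges of $Z$ adjacent to $e$ are not in the hull.

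A shortest cycle is isometrically embedded, and geodesics of length less than $g/2$ are unique. If $Z$ contained another edge $e'$ of $D$, it would thus contain the path from $e$ to $e'$ in the hull. This contradicts our choice of $Z$.
\end{proof}

\subsection{The labels}

Now let $Y_1$ and $Y_2$ be admissible, and add an index $t$ to the objects $L,H,W,D,\iota$ attached to $Y_t$. We denote the marked edges by $e_k,e_k^*$ in $Y_1$ and by $f_k,f_k^*$ in $Y_2$.

Let $a_0\in H_1$ and $b_0\in H_2$ be the involutions called $a$ in \S\ref{section:groups}. Alternating groups are $2$-generated, so we can choose non-trivial generators $a_1,\dots,a_4$ of $H_1$ and $b_1,\dots,b_4$ of $H_2$. For $0\leq k\leq 4$, set
$$\tau_{e_k}=b_k^*,\qquad\tau_{e_k^*}=b_k,\qquad\sigma_{f_k}=a_k,\qquad\sigma_{f_k^*}=a_k^*.$$
The inverse edges get the inverse labels, and all other edges are inactive.

Condition $(*)$ only has to be checked for pairs of active edges. For these it follows from Lemma~\ref{lemma:L}(i), as the next table shows.
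$$\begin{array}{c|cc}
 & f_k & f_k^*\\ \hline
e_j & a_k\text{ fixes }e_j & b_j^*\text{ fixes }f_k^*\\
e_j^* & b_j\text{ fixes }f_k & a_k^*\text{ fixes }e_j^*
\end{array}$$
The graphs $Y_t^\circ$ are connected by Lemma~\ref{lemma:connected}. So we have a twisting datum. \emph{From now on, $X$ is the associated complex and $\Gamma=\pi_1(X)$.}

Note that $\tau_{\iota_1e}=\iota_2\tau_e\iota_2$ and $\sigma_{\iota_2f}=\iota_1\sigma_f\iota_1$ for all $e$ and $f$. Hence $(x,y)\mapsto(\iota_1x,\iota_2y)$ defines an involution of $X$. Its lifts generate, together with $\Gamma$, a group $\hat\Gamma\leq\Aut(T_1)\times\Aut(T_2)$ that contains $\Gamma$ with index $2$.

\section{Projections on the two trees}\label{section:projections}

\subsection{A linear subcomplex}\label{subsection:linear}

Let $Y_t'$ be the union of $Y_t-D_t$ with the four edges of $D_t$ of index $k=0$. This subgraph is $W_t$-invariant. The labels of the edges of $Y_1'$ lie in $W_2$, and those of $Y_2'$ lie in $W_1$. Let $X'$ be the subcomplex of $X$ formed by the cells over $Y_1'$ and $Y_2'$. A rectangle spanned by two paths of $X'$ is then contained in $X'$.

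\begin{proposition}\label{proposition:linear}
The complex $X'$ contains a horizontal loop $u$ with the following property. For each $n\geq 1$, there is a vertical path $w$ in $X'$, with the same origin as $u$, such that $u^n*w\neq w$. The same holds with the two directions exchanged.
\end{proposition}

\begin{proof}
Call the eight unoriented edges of index $0$ \emph{special}. They form four classes:
$$E=\{e_0,a_0^*e_0\},\quad F=\{f_0,b_0^*f_0\},\quad E^*=\{e_0^*,a_0e_0^*\},\quad F^*=\{f_0^*,b_0f_0^*\}.$$
Each class contains one active edge, to which we give the \emph{bit} $1\in\FF_2$. The other edge has bit $0$. The groups $W_t$ preserve the classes, and the non-special edges of $Y_t'$ are inactive. Consider the cyclic order
$$E\to F\to E^*\to F^*\to E.$$
By our choice of labels, the label of the active edge of a class exchanges the two edges of the next class and fixes those of the previous class. The squares of $X'$ thus obey the following rule. When two special edges meet at a corner, one of their classes precedes the other. On passing to the opposite sides of the square, the bit of the first edge is unchanged and is added to the bit of the second. In all other squares, no class or bit changes. This rule is invariant under a shift of the cyclic order, so it suffices to prove the first assertion.

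By Lemma~\ref{lemma:connected}, there is a closed path in $Y_1'$ that crosses special edges exactly twice: first the edge of bit $0$ in $E$, and then the edge of bit $0$ in $E^*$. It has no active edge, so it lifts to a loop $u$ in $X'$.

Let $w$ be a vertical path in $X'$ whose special edges belong alternately to $F$ and $F^*$, with successive bits $p_0,p_0^*,\dots,p_{m-1},p_{m-1}^*$. By Lemma~\ref{lemma:connected}, such a path exists, with the same origin as $u$, for each $m$ and each choice of bits. Encode the bits by
$$P=\sum_kp_k\xi^k,\qquad P^*=\sum_kp_k^*\xi^k\qquad\text{in }\FF_2[\xi]/(\xi^m).$$
Transport along a non-special edge does not change $(P,P^*)$. An edge of bit $0$ in $E$ has acquired the bit $p_0^*+\dots+p_{k-1}^*$ when it meets the edge carrying $p_k$. Transport along it thus replaces $P$ by $P+\xi P^*/(1-\xi)$. In the same way, transport along an edge of bit $0$ in $E^*$ replaces $P^*$ by $P^*+P/(1-\xi)$. Hence transport along $u$ acts on $(P,P^*)$ by the reduction modulo $\xi^m$ of
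$$M=\begin{pmatrix}1&0\\ \frac1{1-\xi}&1\end{pmatrix}\begin{pmatrix}1&\frac \xi{1-\xi}\\ 0&1\end{pmatrix}\in\mathrm{SL}_2(\FF_2[[\xi]]).$$
The trace of $M$ is $\xi/(1-\xi)^2$, which is transcendental over $\FF_2$. So no eigenvalue of $M$ is a root of unity, and $M^n$ does not fix the vector $(1,0)$. It does not fix it modulo $\xi^m$ either, once $m$ is large enough. The corresponding path $w$ is as required.
\end{proof}

\subsection{Density}

\begin{proposition}\label{proposition:dense}
For a suitable legal coloring of $T_t$, we have $\overline{\proj_t(\Gamma)}=G_t$.
\end{proposition}

\begin{proof}
We treat $t=1$, the other case being symmetric. For each vertex $y$ of $T_2$, the tree $T_1\times\{y\}$ maps to the horizontal graph of $X$, and then to $Y_1$. This map is a covering, so the coloring of $Y_1$ pulls back to a legal coloring $i_y$ of $T_1$. The group $\hat\Gamma$ permutes these colorings: we have $i_{\gamma y}(\gamma x)=i_y(x)$ for all $\gamma\in\hat\Gamma$.

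Let $y$ and $y'$ be adjacent. On the neighbors of a given vertex of $T_1$, the colorings $i_y$ and $i_{y'}$ differ by a local action of some $\sigma_f$, which is an even permutation. So they differ by an even permutation for all $y$ and $y'$. With respect to any one of these colorings, we thus have $\proj_1(\hat\Gamma)\leq U(\Alt(d_1))$. The subgroup $\Gamma$ preserves the types in $T_1$, while $\hat\Gamma$ does not.

Let $(x,y)$ be a vertex of $X$ and let $f$ be an active edge of $Y_2$. Since $Y_2^\circ$ is connected, there is a closed path at $y$ that crosses $f$ once and crosses no other active edge. It lifts to a vertical path from $(x,y)$ to $(\sigma_fx,y)$. Transport along this path sends the horizontal edge over $e$ to the one over $\sigma_fe$. By Lemma~\ref{lemma:L}(ii), the labels $\sigma_f$ generate $L_1$. So for each $s\in L_1$ there is a vertical path from $(x,y)$ to $(sx,y)$ whose transport is given by $s$.

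This has two consequences. First, two vertices of $X$ whose first coordinates have the same type are joined by a vertical path. Hence $\Gamma$ is transitive on each type of vertices of $T_1$, and $\hat\Gamma$ is vertex-transitive. Second, taking $s$ in the stabilizer of $x$, we see that the vertical loops at $(x,y)$ induce all even permutations of the horizontal edges there.

Finally, Proposition~\ref{proposition:linear} provides an element of $\proj_1(\Gamma)$ of infinite order that fixes a vertex. So $\overline{\proj_1(\hat\Gamma)}$ is non-discrete, and it equals $U(\Alt(d_1))$ by Theorem~\ref{theorem:BM}(ii). Its subgroup $\overline{\proj_1(\Gamma)}$ is type-preserving and has index at most $2$, so it is $G_1$.
\end{proof}

\section{Virtually simple lattices}\label{section:simple}

\begin{proposition}\label{proposition:nonrf}
If $Y_1$ and $Y_2$ are finite, then $\Gamma$ is not residually finite.
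\end{proposition}

\begin{proof}
We exhibit finitely many non-trivial conjugacy classes of $\Gamma$ such that each normal subgroup of finite index contains one of them. This is impossible in a residually finite group.

Consider a vertex $z=(x,y)$ of $X$ and a non-trivial element $b\in W_2$ that fixes $y$. By Lemma~\ref{lemma:connected}, the graph $Y_2-D_2$ is finite and connected, with all degrees at least $3$. The element $b$ acts non-trivially on it, hence also on its fundamental group at $y$. Indeed, an automorphism of the universal cover that commutes with the deck group fixes all ends, and is therefore trivial. So we can choose a closed path $c$ at $y$ in $Y_2-D_2$ which is not homotopic to $bc$. The paths $c$ and $bc$ have no active edge, so they lift to vertical loops at $z$, for which we keep the same names. Set
$$\gamma_{z,b}=c^{-1}\cdot(bc)\in\pi_1(X,z).$$
This element is non-trivial, since a vertical loop that is null-homotopic in $X$ projects to a null-homotopic loop in $Y_2$. There are only finitely many pairs $(z,b)$.

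Now let $K$ be a normal subgroup of finite index in $\Gamma$. As $K$ is normal, it makes sense to say that a loop at any vertex belongs to $K$. Let $u$ be given by Proposition~\ref{proposition:linear} and choose $n\geq1$ with $u^n\in K$. Let $w$ be a shortest vertical path in $X'$ such that $u^n*w\neq w$, and let $w_0$ be $w$ without its last edge.

We have $u^n*w_0=w_0$. So in the rectangle spanned by $u^n$ and $w_0$, the side $u'$ opposite to $u^n$ is a horizontal loop in $X'$, based at the end $z=(x,y)$ of $w_0$. It is homotopic to $w_0^{-1}u^nw_0$, so it belongs to $K$. Put $b=\tau(u')\in W_2$. Then $b$ fixes $y$, because $u'$ is closed. Also $b\neq1$, because transport along $u'$ moves the last edge of $w$.

Consider the rectangle spanned by $u'$ and by the loop $c$ chosen for $(z,b)$. Each of its vertical edges lies over a $W_2$-translate of an edge of $c$. Since $D_2$ is $W_2$-invariant and contains all active edges, these translates are inactive. The side opposite to $u'$ is therefore $u'$ itself, and the side opposite to $c$ is $bc$. We get $bc=u'^{-1}cu'$ in $\pi_1(X,z)$, so that
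$$\gamma_{z,b}=c^{-1}u'^{-1}cu'\in K.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:surgery}]
The complex $X$ of \S\ref{section:datum} is finite. It contains $Y_1^\circ\times Y_2^\circ$, and $Y_t^\circ$ is obtained from $Y_t$ by deleting ten edges. By Proposition~\ref{proposition:dense}, $\Gamma$ is a cocompact lattice in $G$ with dense projections. It is virtually simple by Theorem~\ref{theorem:BM}(i), Theorem~\ref{theorem:NST} and Proposition~\ref{proposition:nonrf}. The bound on the systole is Proposition~\ref{proposition:systole}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:log}]
For $m$ large, apply Theorem~\ref{main:surgery} to the two graphs given by Lemma~\ref{lemma:girth}. The resulting lattice $\Gamma_m$ has systole at least a constant times $\log m$. The number $\vol(\Gamma_m)=|V(Y_1)|\cdot|V(Y_2)|$ tends to infinity and is bounded by a polynomial in $m$.
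\end{proof}

\begin{proof}[Proof of Corollary~\ref{main:simple}]
Let $\Lambda_m$ be the simple subgroup of finite index in $\Gamma_m$. We have $\sys(\Lambda_m)\geq\sys(\Gamma_m)$, which tends to infinity. The closure of $\proj_t(\Lambda_m)$ has finite index in the infinite simple group $G_t$, so it equals $G_t$. The Euler characteristic of $\Lambda_m$ is $\vol(\Lambda_m)(d_1-2)(d_2-2)/4$. It tends to infinity, so the groups $\Lambda_m$ fall into infinitely many isomorphism classes. Finally, for each $R$ and all large $m$, every ball of radius $R$ in $\Lambda_m\backslash(T_1\times T_2)$ is isomorphic to a ball of $T_1\times T_2$.
\end{proof}

\section{About discrete subgroups of infinite covolume}

\begin{proof}[Proof of Theorem~\ref{main:confined}]
Start with a finite admissible graph $N_t\backslash T_t$ and let $Y_t=[N_t,N_t]\backslash T_t$. This is an infinite admissible graph. The group $\Gamma$ of \S\ref{section:datum} is discrete and torsion-free, and it has dense projections in $G$ by Proposition~\ref{proposition:dense}. It acts freely with infinitely many orbits of vertices, so its covolume is infinite.

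The proper normal subgroups of $G$ are $1$, $G_1$ and $G_2$. The intersection $\Gamma\cap G_t$ is discrete and is normalized by the dense subgroup $\proj_t(\Gamma)$. It is thus normal in $G_t$, and hence trivial.

Let $g_1$ be the girth of $Y_1$. Each vertex of $Y_1$ lies on a cycle of length $g_1$, and only finitely many such cycles contain an active edge. So each vertex $x$ is joined, by a path $p$ of uniformly bounded length, to a cycle $Z$ of length $g_1$ without active edges. The closed path $pZp^{-1}$ has trivial total label, so it lifts to a horizontal loop at each vertex $(x,y)$ of $X$. The corresponding element of $\Gamma$ is hyperbolic on $T_1$.

Fix a vertex $(x_1,x_2)$ of $T_1\times T_2$. It follows that there is a constant $C$ such that each conjugate of $\Gamma$ in $G$ meets the compact set
$$\{(h_1,h_2)\in G\mid 1\leq \mathrm{dist}(x_1,h_1x_1)\leq C,\ h_2x_2=x_2\}.$$
Each Chabauty limit of conjugates also meets this set, so it is not contained in $G_2$. By symmetry, it is not contained in $G_1$ either.
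\end{proof}

\section{About spectral gaps and products of three trees}\label{section:remarks}

The lattices of Theorem~\ref{main:log} imitate congruence subgroups geometrically, but not spectrally. Let $S$ consist of half of the vertices of type $0$ in $Y_2$. At most $10\,|V(Y_2)|$ horizontal edges of $X$ leave the set $V(Y_1)\times S$, which fills about half of a connected component of the horizontal graph. So the Cheeger constants of the horizontal graphs tend to $0$. We do not know whether this can be avoided.

\begin{question*}
Is there a sequence of virtually simple cocompact lattices in $G$, with systole tending to infinity, for which the components of the horizontal and vertical graphs form a family of expanders?
\end{question*}

Our method gives no simple lattice in a product of three trees. Such a lattice would act faithfully on the third tree, so its vertex stabilizers there would be residually finite lattices in the product of the first two trees. By Proposition~\ref{proposition:nonrf}, none of the lattices built here can play that role.

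\end{document}
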